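\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,cite}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calY}{\mathcal{Y}}
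\newcommand{\calT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Def}{\overset{{\rm def}}{=}}

\title{The purely inseparable Abhyankar Conjecture\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a smooth affine curve over an algebraically closed field of characteristic $p>0$. Otabe asked whether the finite local quotients of Nori's fundamental group scheme $\pi^N(U)$ are characterized by a bound on their character groups. We prove that they are, for every $U$ and every $p$, and we solve all finite local embedding problems. We also determine all finite quotients of $\pi^N(\A^1)$, local or not: they are the finite group schemes with no nontrivial linearly reductive quotient. No classification of simple Lie algebras is used.
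\end{abstract}

\section{Introduction}

\subsection{Finite quotients of Nori's fundamental group scheme}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $U$ a smooth connected affine curve over $k$. Nori's fundamental group scheme $\pi^N(U)$ \cite{no82} is the profinite group scheme whose homomorphisms to a finite group scheme $G$ correspond to pointed $G$-torsors over $U$. A torsor is called \textit{saturated} when its homomorphism is surjective.

The finite \'etale quotients of $\pi^N(U)$ are given by the Abhyankar Conjecture, a theorem of Raynaud \cite{ra94} and Harbater \cite{ha94}. For $U=\A^1_k$ they are the finite groups with no nontrivial quotient of order prime to $p$.

Otabe \cite{ot18} began the study of the finite \textit{local}, that is, connected, quotients. Let $\gamma$ be the $p$-rank of the smooth compactification of $U$ and $n$ the number of points at infinity. He showed that
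\begin{equation}\label{eq:mu}
H^1(U,\mu_{p^m})\simeq(\Z/p^m\Z)^{\oplus\gamma+n-1},
\end{equation}
so that the character group $\X(G)\Def\Hom(G,\G_m)$ of a finite local quotient $G$ embeds in $(\Q_p/\Z_p)^{\oplus\gamma+n-1}$ (cf.~\cite[Section 3.1]{ot18}). He asked whether this is the only constraint.

\begin{ques}\label{ques}(cf.~\cite[Question 3.3]{ot18})
Is every finite local $k$-group scheme $G$ whose character group embeds in $(\Q_p/\Z_p)^{\oplus\gamma+n-1}$ a quotient of $\pi^N(U)$?
\end{ques}

\subsection{Main results}

Our first theorem answers the question in the stronger form of embedding problems.

\begin{thm}\label{thm:local}
Let $G\twoheadrightarrow Q$ be a surjection of finite local $k$-group schemes.\\
(1) Every homomorphism $\pi^N(U)\to Q$ lifts to $G$.\\
(2) A surjection $\pi^N(U)\twoheadrightarrow Q$ lifts to a surjection $\pi^N(U)\twoheadrightarrow G$ if and only if $\X(G)$ embeds in $(\Q_p/\Z_p)^{\oplus\gamma+n-1}$.\\
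In particular, Question \ref{ques} has an affirmative answer for all $p$, $U$ and $G$.
\end{thm}

For the affine line we can treat all finite group schemes at once. Recall that a finite $k$-group scheme is \textit{linearly reductive} if and only if it is an extension of a constant group of order prime to $p$ by a local diagonalizable group scheme (cf.~\cite[Section 2]{aov08}).

\begin{thm}\label{thm:line}
A finite $k$-group scheme is a quotient of $\pi^N(\A^1_k)$ if and only if it has no nontrivial linearly reductive quotient.
\end{thm}

\begin{rem}
(1) Theorem \ref{thm:local}(1) says that the maximal local quotient of $\pi^N(U)$ is projective among pro-local group schemes.\\
(2) Theorem \ref{thm:line} extends Raynaud's theorem, which we use for the \'etale quotient $G/G^0$.\\
(3) We do not determine the quotients that are neither local nor \'etale for a general $U$. Nor do we prove the refinement of Question \ref{ques}, posed in \cite{ot21}, which asks for tame ramification at all but one point.
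\end{rem}

\subsection{Earlier work and the method}

Question \ref{ques} was answered in \cite{ot18} for nilpotent $G$, for the Frobenius kernels of semisimple simply connected groups over $\A^1_k$, and for those of $\GL_2$ over $\G_m$ when $p=2$. The solvable case was settled in \cite{ot21} by Serre's method of embedding problems \cite{se90}. Our treatment of abelian kernels in Theorem \ref{thm:local} follows these two papers of Otabe. Otabe, Tonini and Zhang \cite{otz22} realized the non-abelian simple local group schemes over $\A^1_k$ for $p>5$, using the classification of simple Lie algebras.

The main task is to lift a torsor through a non-abelian minimal normal subgroup $N$. Lifts are connections with zero $p$-curvature (Section \ref{sec:conn}). We degenerate the curve so that the problem has an obvious solution on the special fibre. This solution deforms, with prescribed jets, as soon as there is a family of solutions near infinity that has bounded poles and carries a suitable horizontal section of the twist of $\Lie N$ (Section \ref{sec:patch}). To produce such a family, we solve the problem on a disc of large radius over a valued field, and then replace the uniformizer of that field by a $p$-th power of the coordinate at infinity (Section \ref{sec:main}).

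Several ideas are borrowed. The degenerations are in the spirit of formal patching \cite{ha94}. Deforming a multisection, and adding poles to remove obstructions, is modelled on Graber--Harris--Starr \cite{ghs03} and de Jong--Starr \cite{djs03}. We move tori by Winter's toral switching \cite{wi69}.

\begin{nota}
The letter $q$ denotes a power of $p$. On a smooth curve over a perfect ring, $\Omega$ is the module of relative differentials and $C$ is the Cartier operator, so $C(f^p\theta)=fC(\theta)$. On an affine curve, $C$ has a right inverse $\varsigma$ with $\varsigma(f\theta)=f^p\varsigma(\theta)$. We put $A((1/y))=A[[1/y]][y]$. A \textit{local field} is a Laurent series field in one variable over an algebraically closed field containing $k$. The twist of a $G$-scheme $E$ by a torsor $P$ is written $E^P$.

An element $h$ of a restricted Lie algebra is \textit{toral} if $h^{[p]}=h$. A \textit{torus} is a bundle of abelian restricted Lie algebras that has a toral basis \'etale locally. Its \textit{characters} are the linear forms that take values in $\F_p$ on toral elements.
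\end{nota}

\section{Lifts of torsors and connections}\label{sec:conn}

\subsection{Saturated torsors}\label{sec:sat}

Let $H$ be a finite local group scheme. Let $R$ be the ring of a smooth connected affine curve, a completed local ring of such a curve, or a local field. For $q$ large, an $H$-torsor over $R$ has a unique trivialization over $R^{1/q}$. It is therefore given by a unique cocycle in $H(R^{1/q}\otimes_RR^{1/q})$.

The \textit{image} of the torsor is the smallest closed subgroup through which this cocycle factors. It is the smallest subgroup to which the torsor reduces, and the reduction is unique. The image commutes with extension of the algebraically closed ground field. It is unchanged by completion and by generically \'etale base change, since these induce injections on $R^{1/q}\otimes_RR^{1/q}$.

\begin{lem}\label{lem:sat}
Let $G$ be a finite group scheme, $P$ a pointed $G$-torsor over $U$, and $V=P/G^0$. Then $P$ is saturated if and only if $V$ is connected and the $G^0$-torsor $P\to V$ has image $G^0$.
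\end{lem}

\begin{proof}
Suppose that the two conditions hold and that $P$ reduces to $H$. Then $H$ maps onto $G/G^0$ and $P\to V$ reduces to $H\cap G^0$, so $H=G$. Conversely, if $P$ is saturated then $V$ is connected. The image $H$ of $P\to V$ and the reduction to $H$ are canonical, hence stable under $G(k)$. So $P$ reduces to $H\rtimes G(k)$, and $H=G^0$.
\end{proof}

\subsection{Connections}

Until the end of Section \ref{sec:patch} we fix an exact sequence of finite group schemes
\begin{equation*}
1\to N\to G\to Q\to1
\end{equation*}
with $N$ of height one, and a saturated $Q$-torsor $P$ over $U$. Put $\fn=\Lie N$ and $U'=\Spec\calO(U)^{1/p}$.

The Frobenius homomorphism of $G$ factors through $Q$. Pushing $P$ out along it and untwisting gives a $G$-torsor $P'$ over $U'$ with $P'/N=P_{U'}$. Every lift of $P$ to a $G$-torsor becomes canonically isomorphic to $P'$ over $U'$. Let $\calN$ be the twist of $\fn$ by $P'$. It is a bundle of restricted Lie algebras.

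Let $V$ be a smooth affine curve over a $k$-algebra, with a $k$-morphism $V\to U'$. By a \textit{connection} over $V$ we always mean a $G$-invariant relative connection on the algebra $\calO(P'_V)$ that extends the pullback of the canonical connection on $\calO(P_{U'})$. Two connections differ by a section of $\Omega\otimes\calN$. The $p$-curvature $\psi(\nabla)$ is a horizontal section of $\Omega^{\otimes p}\otimes\calN$. We call $\nabla$ \textit{flat} if $\psi(\nabla)=0$.

By Cartier descent \cite[Theorem 5.1]{ka70}, lifts of $P$ correspond to flat connections over $U'$. The same holds after \'etale base change and completion. The lifts of $P$ form a gerbe over $U$, and gerbes are smooth \cite[Tag 0DN8]{stacks}. So $P$ lifts over every completed local ring of $U$. In particular connections exist locally, hence over the affine curve $U'$.

If $z_i$ are commuting horizontal sections of $\calN$, then Jacobson's formula gives
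\begin{equation}\label{eq:psi}
\psi\Bigl(\nabla+\sum\theta_i\otimes z_i\Bigr)=\psi(\nabla)+\sum\bigl(\theta_i^p\otimes z_i^{[p]}-C(\theta_i)^p\otimes z_i\bigr).
\end{equation}

\begin{lem}\label{lem:M}
Let $V^{(1)}$ be the relative Frobenius twist of $V$. The functor that sends a $V^{(1)}$-scheme $S$ to the set of flat connections over $V\times_{V^{(1)}}S$ is represented by a smooth affine $V^{(1)}$-scheme $M_V$. Its tangent module at $\nabla$ is $\nabla(\calN)\subset\Omega\otimes\calN$.
\end{lem}

\begin{proof}
The functor is a closed subscheme of an affine bundle. Let $t$ be a local coordinate on $V$ and $I$ a square-zero ideal on an affine $S$. Lift a flat connection modulo $I$ arbitrarily. Its $p$-curvature is a horizontal section with coefficients in $I$. Adding $dt\otimes a$, with $a\in I\calN$, changes the $p$-curvature by $dt^p\otimes\nabla_{d/dt}^{p-1}a$. By Cartier descent for $I\calN$, the image of $\nabla_{d/dt}^{p-1}$ is the module of horizontal sections, and its kernel is the image of $\nabla_{d/dt}$.
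\end{proof}

Let $R$ be a completed local ring or a local field of a smooth curve that is generically \'etale over $U_F$, where $F\supset k$ is algebraically closed. After a finite separable extension, trivial in the first case, the cover $P/Q^0$ has a section. Lifts of $P$ over $R$ then give $G^0$-torsors. We call a lift \textit{locally saturated} if this torsor has image $G^0_F$.

\begin{lem}\label{lem:dense}
The locally saturated lifts are open and dense in the space of all lifts over $R$, for the valuation topology on connections.
\end{lem}

\begin{proof}
Let $H(\sigma)$ be the image of a lift $\sigma$. It maps onto $Q^0_F$ by Lemma \ref{lem:sat}. The cocycle depends continuously on the connection, by Taylor's formula for the descent datum. It is an $F$-linear map on the finite-dimensional space $F[G^0]$, so its kernel can only shrink under a small perturbation. Thus $H(\sigma')\supset H(\sigma)$ for $\sigma'$ near $\sigma$. This proves openness.

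In a given nonempty open set, choose $\sigma$ with $H=H(\sigma)$ of maximal order. All nearby lifts have image $H$, so their connections preserve the unique reduction of $P'$ to $H$. Hence they differ by forms with values in the twist of $\Lie(H\cap N_F)$. By Lemma \ref{lem:M}, the same is true of all elements of $\nabla(\calN)$. These generate $\Omega\otimes\calN$. So $H\supset N_F$ and $H=G_F^0$.
\end{proof}

\subsection{Tori}

Let $Z_s$ be the scheme of $s$-tuples $h=(h_1,\dots,h_s)$ of linearly independent commuting toral elements of $\fn$. The groups $G$ and $\GL_s(\F_p)$ act on it, and the actions commute. Over $Z_s$ we have a decomposition $\fn\otimes\calO=\bigoplus_{\beta\in\F_p^s}\fn_\beta$ into weight bundles. The next lemma is known (cf.~\cite{fv00}).

\begin{lem}\label{lem:Z}
The scheme $Z_s$ is smooth and affine. Its tangent bundle is $\bigoplus_{\beta\neq0}\fn_\beta$, where $e\in\fn_\beta$ corresponds to $(\beta_ie)_i$. In particular it is generated by the vector fields coming from $\fn$.
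\end{lem}

\begin{proof}
Consider first all commuting toral tuples. The $p$-th power of any lift of $h_1$ across a square-zero ideal is a toral lift. Its centralizer is a direct summand, in which we lift $h_2$, and so on. This gives smoothness. A tangent vector $(a_i)$ satisfies $({\rm ad}\,h_i)^{p-1}a_i=a_i$ and $[h_i,a_j]=[h_j,a_i]$, which gives the stated description. In particular $0$ is an isolated toral element. For commuting toral elements, linear independence is the same as independence over $\F_p$. It is therefore an open and closed condition.
\end{proof}

From now on $s$ is the maximal dimension of a torus in $\fn$, and $\ell=\dim\fn+1$. For $h\in Z_s$, the semisimple part of an element of $\fn_0$ lies in the span of $h$. If $z$ lies in any $\fn_\beta$, then $z^{[p]}\in\fn_0$, so $z^{[p]^\ell}$ lies in the span of $h$.

For a torus $\ft$ on a curve, define $\bC$ on $\Omega\otimes\ft$ by $\bC(\theta\otimes h^{[p]})=C(\theta)\otimes h$. Suppose that $\ft\subset\calN$ has horizontal toral sections. By (\ref{eq:psi}), adding $\omega\in\Omega\otimes\ft$ to the connection adds $(\omega-\bC\omega)^{[p]}$ to the $p$-curvature.

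\begin{lem}\label{lem:torus}
Let $V$ be a smooth affine curve over an algebraically closed field, or the spectrum of a local field.\\
(1) For every torus $\ft$ on $V$, the map $1-\bC$ is surjective on $\Omega\otimes\ft$.\\
(2) Let $V\to U'$ be a morphism and $\ft\subset\calN_V$ a subbundle that is a torus of rank $s$. Then there is a flat connection over $V$ for which the toral sections of $\ft$ are horizontal.
\end{lem}

\begin{proof}
(1) The trace from a finite \'etale cover is surjective and commutes with $\bC$. So it is enough to treat $1-C$ on $\Omega$. For a curve, $\Omega$ is a union of finite-dimensional $C$-stable spaces, on which $1-C$ is surjective by Lang's theorem. For $F((t))$, the same argument works modulo $F[[t]]dt$. For $\eta\in F[[t]]dt$ we have $\eta=(1-C)(-\sum_{i\ge1}\varsigma^i\eta)$, where $\varsigma(dt)=t^{p-1}dt$.

(2) Start with any connection. The derivatives of a toral basis form a tangent vector to $Z_s$. By Lemma \ref{lem:Z}, adding a unique form with values in $[\ft,\calN]$ makes them vanish. The $p$-curvature is then locally $\theta^p\otimes z$, with $z$ horizontal and centralizing $\ft$. The form $\varsigma(\theta)\otimes z$ is globally well defined. By (\ref{eq:psi}), adding it turns the $p$-curvature into $\varsigma(\theta)^p\otimes z^{[p]}$. After $\ell$ such steps the $p$-curvature takes values in $\ft$, and (1) applies.
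\end{proof}

\section{Patching at infinity}\label{sec:patch}

In this section $N$ is a \textit{non-abelian minimal normal subgroup} of $G$. Thus $\fn$ has no $G$-stable restricted ideal other than $0$ and $\fn$, and its centre is zero.

\subsection{Approximation lemmas}

\begin{lem}\label{lem:tube}
Let $A$ be $k[y]$ or $k[[\ep]]((1/y))$, let $W$ be a smooth affine $A$-scheme, and let $w\in W(A)$. Let $f_1,\dots,f_m$ be functions that vanish at $w$ and form a basis of its conormal module. Let $\tau\in W(A[[\xi_1,\dots,\xi_m]])$ be the point with $\tau(0)=w$ and $f(\tau)=\xi$. Then there is a constant $c$ such that, in the coordinates of $\tau$, the terms of degree $i$ in $\xi$ have degree at most $c(i+1)$ in $y$.
\end{lem}

\begin{proof}
Let $u$ be affine coordinates centred at $w$. We can write $u=Bf+R(u)$, where $B$ is a matrix over $A$ and the polynomials $R$ have no terms of degree less than two. Let $c_0\ge0$ bound the degrees in $y$ of all their coefficients. Induction gives the bound $c_0(2i-1)$ for $i\ge1$.
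\end{proof}

Such $f_i$ exist because $A$ is a principal ideal domain. When $A=k[[\ep]]((1/y))$, we rescale $\xi$ by a large power of $1/y$, so that the terms of degree $i\ge1$ have coefficients in $y^{-i}k[[\ep,1/y]]$. We call the resulting map $\xi\mapsto\tau(\xi)$ a \textit{tube} around $w$. If $F$ is a field over $k[[\ep]]$, the tube maps $F[[1/y]]^m$ onto a neighbourhood of $w$ in $W(F((1/y)))$.

We shall use successive approximation in the following form.
\begin{quote}
(A) Let $L:V_1\to V_2$ be a surjection of $k$-vector spaces. Suppose that a map $\Theta:\ep V_1[[\ep]]\to\ep V_2[[\ep]]$ satisfies $\Theta(v+\ep^iv')\equiv\Theta(v)+\ep^iLv'$ modulo $\ep^{i+1}$ for all $i\ge1$. Then $\Theta$ has a zero.
\end{quote}

\begin{lem}\label{lem:kron}
Let $K=k((1/y))$, and let $\mathcal{E}\subset K^\nu$ be a $K$-subspace that lies in no hyperplane defined over $k(y)$. Then $\mathcal{E}+y^Jk[y]^\nu$ is dense in $K^\nu$ for every $J$.
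\end{lem}

\begin{proof}
A continuous $k$-linear form that vanishes on $y^Jk[y]^\nu$ is $v\mapsto{\rm res}_\infty\langle a,v\rangle dy$ for some $a\in y^{-J}k[y]^\nu$. If it vanishes on $\mathcal{E}$, then $\langle a,\mathcal{E}\rangle=0$, so $a=0$.
\end{proof}

\subsection{Deformation data}

Let $E$ be a smooth affine $G$-scheme whose components are permuted transitively by $G(k)$. Let $z:E\to\fn$ be an equivariant morphism. Let $\ft\subset\fn\otimes\calO_E$ be an equivariant subbundle that is a torus, commutes with $z$, and contains $z^{[p]^\ell}$.

Let $\widetilde E\to E$ be the finite \'etale cover of toral bases of $\ft$. For a character $\chi$ of $\ft$ on a component of $\widetilde E$, the function $\chi(z^{[p]^\ell})$ is regular and $G^0$-invariant. Put
\begin{equation*}
\lambda_\chi\Def\chi(z^{[p]^\ell})^{1/p^\ell}.
\end{equation*}
This is the value of $\chi$ on the semisimple part of $z$. We call $\chi$ \textit{inessential} if $\lambda_\chi$ is itself regular and $G^0$-invariant, and \textit{essential} otherwise. The inessential characters form an $\F_p$-subspace. Their common kernel descends to an equivariant subtorus $\fe\subset\ft$ on $E$.

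\begin{definition}
We call $(E,z,\ft)$ a \textit{deformation datum} in either of two cases.\\
(a) $\ft=0$, $z\ne0$ and $z^{[p]}=0$. In this case we redefine $\fe=\calO_Ez$.\\
(b) $\fe\neq0$.
\end{definition}

In both cases
\begin{equation}\label{eq:span}
\text{the subspaces $\fe_e$, for $e\in E(k)$, span $\fn$.}
\end{equation}
Indeed, the annihilator of the span is the kernel of the $G$-linear map $\fn^*\to\Hom(\fe,\calO_E)$. So the span is a nonzero $G$-stable ideal. It is restricted because it is spanned by elements whose $p$-th powers lie in it.

\begin{ex}\label{ex:root}
Let $E$ be an open subset of an equivariant vector subbundle of $\fn\times D\to D$, with $z$ the tautological map. Assume that $E$ and $\ft$ are stable under scaling the fibres. Assume also that each point of $D$ is fixed by an element of $\fn$ that acts on the fibre as the identity. The vector field of that element is the Euler field along the fibre, and $\lambda_\chi$ is homogeneous of degree one. So $\chi$ is inessential only if $\lambda_\chi=0$.

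Hence we have a datum of type (b), unless $z^{[p]^\ell}=0$. In the latter case the last nonzero $p$-power of $z$ gives a datum of type (a).
\end{ex}

\begin{lem}\label{lem:nonsplit}
Let $\sigma$ be a locally saturated lift over a local field $K$. The points $e\in E^\sigma(K)$ such that $\lambda_\chi(e)\notin K^{\rm sep}$ for all essential $\chi$ form a dense open set.
\end{lem}

\begin{proof}
Work near a given point. There is a finite separable extension $K_1$, splitting $P/Q^0$, such that all nearby points lift continuously to $K_1$-points of the twist of one component of $\widetilde E$. Then $\lambda_\chi(e)\in K_1^{1/p^\ell}$, and the condition $\lambda_\chi(e)\in K_1$ is closed.

Suppose that this condition holds on a nonempty open set, for an essential $\chi$. Let $j\ge1$ be minimal such that $\mu=\lambda_\chi^{p^j}$ is regular and invariant. On our open set $\mu$ takes values in the closed subfield $K_1^p$. Difference quotients with increments in $K^p$ show that $d\mu(v)\in K_1^p$ for every $K$-rational tangent vector $v$. As $d\mu$ is $K$-linear and $K\not\subset K_1^p$, we get $d\mu=0$ at these points. They are Zariski dense, so $\mu=\mu_1^p$ with $\mu_1$ regular on the component of $\widetilde E$.

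The function $\mu_1$ takes values in $K_1$ on a Zariski dense set of $K_1$-points of the twist. It therefore descends from $K_1^{1/q}$ to $K_1$, which means that the cocycle of $\sigma$ fixes it. Since $\sigma$ is locally saturated, $\mu_1$ is $G^0$-invariant. This contradicts the choice of $j$.
\end{proof}

Suppose that we have a flat connection on a curve over a perfect ring, and a horizontal point of $E^{P'}$. This gives horizontal $z$, $\ft$ and $\fe$ in $\calN$. Horizontal functions are $p$-th powers, so there is a unique $b\in\ft$ with $b^{[p]}=z^{[p]^\ell}$. Consider the elements
\begin{equation}\label{eq:v}
\bC^j(\theta\otimes b),\qquad j\ge\ell,\quad C^\ell\theta=0.
\end{equation}
They lie in $\Omega\otimes\fe$, because $\chi(b)=\lambda_\chi^{p^{\ell-1}}$ is a $p^\ell$-th power when $\chi$ is inessential. The set of these elements is stable under $\bC$ and under multiplication by functions.

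\begin{lem}\label{lem:generate}
At the points given by Lemma \ref{lem:nonsplit}, the elements (\ref{eq:v}) span $\Omega\otimes\fe$ over $K^{1/p}$.
\end{lem}

\begin{proof}
We may split $\ft$ by a separable extension. Write the span as $\Omega\otimes\mathfrak{v}$. Stability under $\bC$ means that $\mathfrak{v}$ lies in the span of $\mathfrak{v}^{[p]}$. The two spaces have the same dimension, so $\mathfrak{v}$ is defined over $\F_p$. Let $\chi$ be a character that vanishes on it. Then $C^\ell(\chi(b)\theta)=0$ whenever $C^\ell\theta=0$. Hence $\chi(b)$ is a $p^\ell$-th power in $K^{1/p}$, that is, $\lambda_\chi(e)\in K$. So $\chi$ is inessential.
\end{proof}

\subsection{The patching theorem}

Let $\calU$ be a smooth affine curve over $k[\ep]$ that is finite and flat over $k[\ep,x]$, and let $\varphi:\calU\to U'$ be a morphism. We assume the following.
\begin{itemize}
\item The special fibre $\ep=0$ is a disjoint union of copies of $\Spec k[x]$, and $P/Q^0$ has connected pullback to each copy.
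\item The map $\varphi$ has zero differential on the special fibre and is generically \'etale on the generic fibre.
\end{itemize}
All connections over $U'$ then have the same pullback $\nabla_0$ to the special fibre, and $\nabla_0$ is flat.

Fix a deformation datum. Put $y=x^p$ and $\Lambda=k[[\ep]]((1/y))$. For a $k[\ep,y]$-algebra $A$, let $Y(A)$ be the set of flat connections over $\calO(\calU)\otimes_{k[\ep,y]}A$. Let $W(A)$ be the set of such connections together with a horizontal point of $E^{P'}$. Thus $Y$ is the Weil restriction of $M_\calU$, and $W$ is that of the twist of $E$ by the universal torsor on $M_\calU$. Both are smooth and affine over $k[\ep,y]$, and $W\to Y$ is smooth.

\begin{thm}\label{thm:patch}
Suppose that there is a point $w\in W(\Lambda)$ whose connection is $\nabla_0$ modulo $\ep$. Let $\hat\sigma\in Y(k[\ep,y]/(y^J))$ be equal to $\nabla_0$ modulo $\ep$. Then, for all but finitely many $c\in k$, the fibre of $\calU$ at $\ep=c$ carries a flat connection congruent to $\hat\sigma$ modulo $y^J$.
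\end{thm}

\begin{proof}
Put $K=k((1/y))$ and $\calR=\calO(\calU)\otimes_{k[\ep,y]}\Lambda$. Choose a morphism $g:Y\to\A^\nu$ over $k[\ep,y]$ that vanishes on $\nabla_0$ and is \'etale along it. Put $\calT=K^\nu/y^Jk[y]^\nu$. The \textit{tail} of a point $\sigma\in Y(K[[\ep]])$ is the class of $g(\sigma)-g(\hat\sigma)$ in $\calT[[\ep]]$. We use the same word for other coefficient rings. We look for a point with zero tail and bounded poles.

\smallskip
\textit{Step 1: general position modulo $\ep$.}
The reduction of $w$ gives, for each component of the special fibre, a $K$-point of a twist of $E$ over $k(y)$. The field $K$ has infinite transcendence degree over $k(y)$. So, after moving $w$ in a tube, we may assume that each of these points maps to a generic point of the twist, while the connection is still $\nabla_0$ modulo $\ep$.

The twists are irreducible by our connectedness assumption. By (\ref{eq:span}), the horizontal part of $\fe$ then lies in no hyperplane over $k(y)$ of the horizontal part of $\calN$. The tangent space $\nabla_0(\calN)\simeq K^\nu$ of $Y$ is the sum, over all components and all $0\le i\le p-2$, of $x^idx$ times the horizontal part of $\calN$. Hence Lemma \ref{lem:kron} applies to its subspace $\nabla_0(\fe)$.

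\smallskip
\textit{Step 2: general position for $\ep\ne0$, in type (b).}
Let $F$ be the completed algebraic closure of $k((\ep))$ and $\fo$ its valuation ring. Take a tube $\tau$ around $w$. For $\xi\in\fo[[1/y]]^m$ we obtain $\nabla_\xi$, $z_\xi$, $\fe_\xi$ and $b_\xi$. Since $W$ is affine, there is also a projector $\pi_\xi$ of $\calN$ onto $\fe_\xi$ that depends regularly on $\tau(\xi)$.

Call a function of $\xi$ \textit{elementary} if it is built from the coordinates of $\tau(\xi)$ and from constants in $\fo((1/x))$, using ring operations and the operations $\sum_{i<p}x^if_i^p\mapsto f_i$. An elementary function has three properties.
\begin{itemize}
\item[(i)] Its pole order is bounded independently of $\xi$.
\item[(ii)] Each of its Laurent coefficients is a polynomial in $p$-power roots of finitely many coefficients of $\xi$.
\item[(iii)] It is uniformly continuous for the $(\ep/y)$-adic topology.
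\end{itemize}
The operator $\bC$ is the inverse of the linearized $p$-map of $\ft$, followed by $C$. The same inverse, followed by a Frobenius splitting, gives $b$. So the coordinates of $b_\xi$ and of the elements (\ref{eq:v}) are elementary.

Apply Lemmas \ref{lem:dense}, \ref{lem:nonsplit} and \ref{lem:generate} at the points at infinity of $\calU_F$. They give $\xi\in F[[1/y]]^m$ at which finitely many elements (\ref{eq:v}) span $\Omega\otimes\fe_\xi$ over $F((1/x))$. We may take their forms $\theta$ to be defined on $\calU$ over $k[\ep^{1/q}]$. Spanning is witnessed by one Laurent coefficient of one minor. By (ii), this coefficient is also nonzero at some $\xi\in\ep k[\ep,1/y]^m$. We centre the tube there and rescale $\xi$ by a large power of $1/y$. Then these elements have full rank in $\Omega\otimes\fe_\xi$ for \textit{all} $\xi$.

\smallskip
\textit{Step 3: a formal solution.}
In type (a), for $f\in\ep\calR$ put
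\begin{equation*}
\sigma(\xi,f)=\nabla_\xi+df\otimes z_\xi.
\end{equation*}
In type (b), define $\Phi$ on $\Omega\otimes\fe_\xi$ by $\Phi(\theta\otimes h)=\varsigma(\theta)\otimes h^{[p]}$, with $\varsigma$ chosen over $k[\ep]$. It is $p$-linear, and $\bC\Phi=1$. For $f\in\ep\calR\otimes\calN$ put
\begin{equation*}
\sigma(\xi,f)=\nabla_\xi+\sum_{i\ge0}\Phi^i\omega_0,\qquad\omega_0=\nabla_\xi(\pi_\xi f).
\end{equation*}
The sum converges $\ep$-adically, and it is fixed by $\bC$ because $\bC\omega_0=0$. In both types $\sigma(\xi,f)$ is flat, by (\ref{eq:psi}).

Let $L$ be the linear part in $(\xi,f)$ of the tail, taken modulo $\ep$. The variable $\xi$ contributes a $k[[1/y]]$-lattice in $K^\nu$, because $W\to Y$ is smooth. The variable $f$ contributes $\nabla_0(\fe)$. By Step 1, $L$ maps onto $\calT$ when $f$ is restricted to a suitable finite-dimensional $k$-space. The same holds if $\xi$ is restricted to $y^{-c}k[[1/y]]^m$, with a space that depends on $c$.

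By (A), there is a pair $(\xi_\infty,f_\infty)$, with coefficients in $\ep k[[\ep]]$, such that $\sigma(\xi_\infty,f_\infty)$ has zero tail. In type (a) this point lies in $Y(\Lambda)$, and we go to Step 5. In type (b) its poles may be unbounded.

\smallskip
\textit{Step 4: bounding the poles, in type (b).}
We work over $\fo((1/x))$ with the Gauss norm. At $\xi_\infty$, the elements of Step 2 have full rank and are defined over $k[[\ep^{1/q}]]((1/x))$ for some $q$. By Weierstrass preparation, the module spanned by (\ref{eq:v}) contains $u\,\Omega\otimes\fe$ for a nonzero polynomial $u\in\fo[x]$. This module is stable under $\bC$, so it contains $C^j(u\Omega)\otimes\fe$. Once $p^j$ exceeds the orders of the zeros of $u$ on $\calU_F$, we have $C^j(u\Omega)=\Omega$ on $\calU_F$. Hence there are $0\neq\varpi\in\fo$ and finitely many elements
\begin{equation*}
v_a(\xi)=\bC^{j_a}(\theta_a\otimes b_\xi)
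\end{equation*}
of the form (\ref{eq:v}) whose span at $\xi_\infty$ contains $\varpi\,\Omega\otimes\fe$.

Choose linear forms $l_a$ on $\Omega\otimes\calN$ such that $\sum v_a(\xi_\infty)l_a$ is multiplication by $\varpi$ on $\Omega\otimes\fe_{\xi_\infty}$. The endomorphism
\begin{equation*}
B_\xi=\sum_a v_a(\xi)\,l_a\circ\pi_\xi+\varpi(1-\pi_\xi)
\end{equation*}
is elementary, commutes with $\pi_\xi$, and equals $\varpi$ at $\xi_\infty$. By (iii), there is $c\ge1$ such that $\varpi^{-1}B_\xi-1$ has entries in $x^{-1}\fo[[1/x]]$ whenever
\begin{equation}\label{eq:ball}
\xi-\xi_\infty\in\ep^cy^{-c}\fo[[1/y]]^m.
\end{equation}
For such $\xi$ we invert $B_\xi$ by the geometric series, which preserves (i) and (ii). Let $f-f_\infty$ range over $\ep^c\fo$ times the finite-dimensional space that Step 3 attaches to $c$.

Fix an integer $r$ and put $\eta=\Phi^r\omega_0$, so that $\|\eta\|\le|\ep|^{p^r}$. Then $\eta=\sum c_av_a(\xi)$ with $c_a=l_a(B_\xi^{-1}\eta)$. Put
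\begin{equation*}
\theta=\sum_ac_a^{p^{j_a}}\theta_a,\qquad
\omega=\sum_{i\le r}\Phi^i\omega_0+\sum_a\sum_{i<j_a}\bC^i\bigl(c_a^{p^{j_a}}\theta_a\otimes b_\xi\bigr).
\end{equation*}
We have $C^\ell\theta=0$ and $(1-\bC)\omega=\eta+(\theta\otimes b_\xi-\eta)=\theta\otimes b_\xi$. It follows from (\ref{eq:psi}) that
\begin{equation*}
\sigma'(\xi,f)=\nabla_\xi+\omega-\sum_{i<\ell}C^{\ell-1-i}(\theta)\otimes z_\xi^{[p]^i}
\end{equation*}
is flat: the $p$-curvature of the last sum telescopes to $\theta^p\otimes z_\xi^{[p]^\ell}$, which cancels that of $\omega$.

Each correction term is a multiple of some $c_a$, and $\|c_a\|\le|\ep|^{p^r}/|\varpi|$. We take $r$ so large that $\|\sigma'-\sigma\|\le|\ep|^{c+1}$ throughout. The family $\sigma'$ has properties (i) and (ii) in $(\xi,f)$. Write $(\xi,f)=(\xi_\infty,f_\infty)+\ep^cv$. Then the tail of $\sigma'$ is $\ep^cLv$ modulo $\ep^{c+1}$.

For each $i$, let $\calT_i$ be the quotient of $\calT$ by the image of $y^{-i}k[[1/y]]^\nu$. Restrict $v$ to the $\fo$-span of a $k$-subspace that $L$ maps isomorphically onto the finite-dimensional space $\calT_i$. Write the coordinates of $Lv$ in $\calT_i$ as $u_j^q$, with $q$ large. By (ii), and since the supremum norm of a polynomial equals its Gauss norm, the vanishing of the tail in $\calT_i\otimes\fo$ is a square system
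\begin{equation*}
u_j^q+\ep G_j(u)=0,\qquad G_j\in\fo[u].
\end{equation*}
The quotient of the $\ep$-adic completion of $\fo[u]$ by these equations is free over $\fo$ of finite positive rank. So the system has a solution in $\fo$. We obtain points $\sigma_i\in Y(\fo((1/y)))$, with poles bounded independently of $i$, whose tails vanish in $\calT_i\otimes\fo$.

Let $\fo^*$ be the ring of sequences in $\fo$ modulo those that tend to zero. The sequence $(\sigma_i)$ defines a point of $Y(\fo^*((1/y)))$ with zero tail.

\smallskip
\textit{Step 5: algebraization.}
Let $A$ be $k[[\ep]]$ in type (a) and $\fo^*$ in type (b). This ring is nonzero, $\ep$-torsion-free and $\ep$-adically separated. We have a point $\sigma\in Y(A((1/y)))$ with zero tail that equals $\nabla_0$ modulo $\ep$.

Since $g$ is \'etale along $\nabla_0$, for each $i$ there is a unique lift of $\nabla_0$ to $(A/\ep^i)[y]$ with coordinates $g(\sigma)$. By uniqueness it agrees with $\sigma$, and with $\hat\sigma$ modulo $y^J$. Hence $\sigma\in Y(A[y])$ and $\sigma\equiv\hat\sigma$ modulo $y^J$. Polynomial points of bounded degree with this congruence are parametrized by a $k[\ep]$-scheme of finite type. Its generic fibre is nonempty, so almost all of its closed fibres are nonempty.
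\end{proof}

\section{Main results}\label{sec:main}

\subsection{Tori over an Artin--Schreier cover}\label{sec:runge}

In this subsection $G$ is local, $N$ is a non-abelian minimal normal subgroup, and $P$ is saturated. Then $s>0$, since otherwise $\fn$ would be nilpotent by Engel's theorem. Fix a component $Z$ of $Z_s$.

For a weight $\alpha$, let $D_\alpha$ be the image of $Z$ in the quotient of $Z_s$ by the stabilizer of $\alpha$ in $\GL_s(\F_p)$. It parametrizes tori of dimension $s$ with one marked weight. Let $E_\alpha$ be the total space of $\fn_\alpha$ over $D_\alpha$, with its tautological map $z$ and the torus $\ft=\Ker\alpha$. We choose $\alpha$ as follows.
\begin{itemize}
\item If $E_0$ is a deformation datum of type (b), take $\alpha=0$.
\item Otherwise take any nonzero weight $\alpha$. One exists because $\fn$ has zero centre, and Example \ref{ex:root} gives a deformation datum on $E_\alpha$.
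\end{itemize}
Put $D=D_\alpha$ and $E=E_\alpha$.

In the second case all characters are inessential for $E_0$. In particular $\lambda_\alpha$ is a regular $G$-invariant function on the bundle $\fn_0$ over $Z$. Being homogeneous of degree one, it is linear on the fibres. It extends $\alpha$ and satisfies $\lambda_\alpha(u^{[p]})=\lambda_\alpha(u)^p$.

We now recall toral switching (cf.~\cite{wi69}). Let $h$ be a point of $Z$, or of a twist of $Z$, over a ring, and let $e\in\fn_\beta$ with $\beta\ne0$. Descending to a noetherian subring, we find a relation $e^{[p]^m}=\sum_{0<i<m}c_ie^{[p]^i}$. Suppose that
\begin{equation}\label{eq:switch}
v_i=v_{i-1}^p+c_iv_{m-1}^p\qquad(0<i<m).
\end{equation}
Then $v=\sum_{i<m}v_ie^{[p]^i}$ satisfies $v-v^{[p]}=v_0e$ and $[h_i,v]=\beta_iv_0e$. By Jacobson's formula, the elements $h_i+\beta_iv$ are toral. They also commute with each other.

Fix a finite morphism $t:U'\to\A^1_k$ whose zeros $x_1,\dots,x_d$ are simple. Let $\calY\to\A^1_k$ be the Weil restriction of $D^{P'}$ along $t$. It is smooth and affine, and its fibre at $0$ is $D^d$.

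\begin{lem}\label{lem:insep}
Let $h_0\in Z(k)$. For some $q$, the scheme $\calY$ has a point over $k[t^{1/q}]$ whose value at $t=0$ is the image of $(h_0,\dots,h_0)$.
\end{lem}

\begin{proof}
Let $A$ be the perfect closure of $\calO(U')$ and $A_0=\calO(U')\otimes_{k[t]}k[t^{1/p^\infty}]\subset A$. Let $\Delta$ be $t$ times the discriminant of $\calO(U')$ over $k[t]$. Then $\Delta A\subset A_0$. Over $A$ the torsor $P'$ is trivial.

By smoothness there is a point $\hat h$ of $Z^{P'}$ over $\calO(U')/\Delta$ with value $h_0$ at every closed point. It is enough to find $h\in Z(A)$ with $h\equiv\hat h$ modulo $\Delta$. Indeed, the coordinates of $h$ on $Z^{P'}$ then lie in $\calO(U')+\Delta A\subset A_0$.

The constant point $h_0$ agrees with $\hat h$ modulo a $p$-power root of $\Delta$. Suppose that $h\equiv\hat h$ modulo $a$, a fractional power of $\Delta$. Modulo $(a^2,\Delta)$, the difference is a tangent vector $\sum_\beta ae_\beta$. For $e=e_\beta$, set $v_{m-1}=a^{p^{m-1}}$ and solve (\ref{eq:switch}) downwards by taking $p$-th roots. This gives $v\equiv ae$ modulo $a^2$. We switch in this way for each $\beta$ in turn, projecting $e_\beta$ to the current weight space. The result agrees with $\hat h$ modulo $(a^2,\Delta)$. Finitely many repetitions finish the proof.
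\end{proof}

\begin{lem}\label{lem:spray}
Let $h_0\in Z(k)$ be general, and let $R$ be the completed local ring of $Z^{P'}$ at the point $h_0$ over $x_j$. The tangent space $T_{h_0}Z$ is spanned by vectors $\bar e$ with the following property. There is a $U'$-morphism $\Spec R[a]\to D^{P'}$ that is the natural map at $a=0$, and whose derivative in $a$ at $a=0$ over the closed point of $R$ is $\bar e$.
\end{lem}

\begin{proof}
Let $e$ be a section of $\fn_\beta$ over $R$, with $\beta\ne0$ and reduction $\bar e\ne0$. Let $f\in R[a]$ be congruent to $a$ modulo $a^2$. The equations (\ref{eq:switch}) with $v_0=f$ define an \'etale scheme over $R[a]$. It is surjective, because an \'etale endomorphism of $\G_a^{m-1}$ over an algebraically closed field is surjective.

For two solutions, $v-v'$ is a toral element of the span of $h$, and it is killed by $\beta$. So the two switched tuples span the same torus. They define the same point of $D^{P'}$ if $\alpha(v-v')=0$. Near $a=0$ there is a solution $v\equiv ae$ modulo $a^2$. If $\alpha=0$, we take $f=a$ and conclude by descent.

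Suppose that $\alpha\ne0$. Consider the invariant function $\kappa(e)=\lambda_\alpha(e^{[p]})$ on the bundle $\fn_\beta$. We claim that a spanning set of vectors $\bar e$ has lifts $e$ with $\kappa(e)=b^p$ for some $b\in R$. There are two cases.

Suppose that the derivative of $\kappa$ along the fibres is not identically zero. Then it is not identically zero on the fibre over a general $h_0$. The smooth points of the hypersurface $\kappa=1$ span that fibre, and they lift with $\kappa(e)=1$.

Otherwise $d\kappa=0$, by invariance and Lemma \ref{lem:Z}. Formally at $x_j$, the torsor $P'$ is the pullback of a lift of $P$ over $k[[t^p]]$. So $\kappa$ also has zero absolute differential on the twist, and $\kappa(e)\in R^p$ for every $e$. This proves the claim.

Take $f=a-b^{p-1}a^p$. For every solution $v$, the function $u=\lambda_\alpha(v^{[p]})$ satisfies $u-u^p=f^pb^p$. The function $(ba)^p$ satisfies the same equation. Hence the locus $u=(ba)^p$ is open and closed in the scheme of solutions.

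This locus meets every geometric fibre. If $\alpha$ is nonzero on some toral element of the restricted algebra generated by $e$, then $u$ takes all $p$ possible values on the fibre. If not, then $\lambda_\alpha$ vanishes on the algebra generated by $e^{[p]}$, so $u=0$ and $b=0$ there. Any two solutions in the locus satisfy $\alpha(v-v')=0$, so descent applies again.
\end{proof}

\begin{prop}\label{prop:runge}
Let $\delta$ be an indeterminate. There are a smooth projective curve $\calC$ over $k$, with affine equation $u^q-u=v^{mq+1}$, and a finite set $S\subset\calC(k)$ containing $\infty$ but not $(0,0)$, with the following property. Over the algebraic closure of $k(\delta)$, the morphism $t=\delta^qv:\calC\setminus S\to\A^1$ lifts to $\calY$.
\end{prop}

\begin{proof}
Take $h_0$ as in Lemma \ref{lem:spray}, and take the point of Lemma \ref{lem:insep} over $k[\zeta]$, where $t=\zeta^q$ and $q>1$. Let $y_0\in D^d$ be its value at $0$. Apply Lemma \ref{lem:tube} to $\calY\times_k\Spec k[\zeta]$, with $\eta=t-\zeta^q$ as one of the coordinates. We obtain a point $\rho(\zeta,\eta)\in\calY(k[\zeta][[\eta]])$ over $t=\zeta^q+\eta$, in which the coefficient of $\eta^i$ has degree at most $c(i+1)$.

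On $\calC$, the function $\zeta=u/v^m$ has a simple pole at $\infty$. Moreover $v=\zeta^q+\eta$, where $\eta=-uv^{-mq}$ vanishes at $\infty$ to order $mq(q-1)-1$. Choose $m$ so that this order exceeds $c$. Then $\rho(\delta\zeta,\delta^q\eta)$ converges to a point of $\calY$ over $k[[\delta]]((1/\zeta))$. It lies over $t=\delta^qv$ and is $y_0$ modulo $\delta$. As our local family at $\infty$, we take a tube around this point.

By Lemma \ref{lem:spray}, choose a basis $e_1,\dots,e_\nu$ of $T_{y_0}D^d$ in which each vector comes from such a morphism on one factor. Choose distinct points $c_1,\dots,c_\nu$ of $\calC$ other than $\infty$ and $(0,0)$, and put $S=\{\infty,c_1,\dots,c_\nu\}$. The local family at $c_i$ is obtained as follows. Take any point of $\calY$ over $\widehat\calO_{\calC,c_i}[[\delta]]$ that lies over $t=\delta^qv$ and reduces to $y_0$. Apply to it the morphism attached to $e_i$, with a parameter $a$ that is divisible by $\delta$ and has a pole of order at most $r$.

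Let $g$ be relative \'etale coordinates on $\calY$ centred at $y_0$. We ask that the values of $g$ on the local points come from a single element of $\calO(\calC\setminus S)[[\delta]]^\nu$. The cokernel of the linear part of this condition is a quotient of
\begin{equation*}
\bigoplus_iH^1\bigl(\calC,\calO(rc_i-c'\infty)\bigr)e_i,
\end{equation*}
where $c'$ depends only on the tube. It vanishes for large $r$, so (A) gives a solution.

Since $g$ is \'etale, the local points come from one point of $\calY$ over $\calO(\calC\setminus S)[[\delta]]$. Its poles are bounded, so it is defined over $\calO(\calC\setminus S)\otimes_kk[[\delta]]$. The Nullstellensatz now gives a lift over the algebraic closure of $k(\delta)$.
\end{proof}

\begin{thm}\label{thm:sa}
Every lift of $P$ over a completed local ring of $U$ is approximated to any order by a lift over $U$. In particular, $P$ has a saturated lift.
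\end{thm}

\begin{proof}
Choose $t$ so that it vanishes at the given point. Put
\begin{equation*}
\calU=\Spec\calO(U')[\ep,x]/(t-\ep x).
\end{equation*}
This family satisfies the assumptions of Theorem \ref{thm:patch}, and its fibres at $\ep\neq0$ are $U'$. We choose formal lifts at the other zeros of $t$. All the formal lifts then pull back to a point $\hat\sigma$. It remains to construct $w$.

Let $V=(\calC\setminus S)\times_{\A^1}U'$, taken over the algebraic closure of $k(\delta)$. It is \'etale over the base change of $U'$. By Proposition \ref{prop:runge} it carries a point of $D^{P'}$. By Lemma \ref{lem:torus}(2), this point is horizontal for some flat connection. With $z=0$ it gives a horizontal point of $E^{P'}$.

All these data are defined over a finite extension $F_1$ of $k(\delta)$. Complete $F_1$ at a pole of $\delta$, and identify the completion with $k((1/y))$, where $y=x^p$. Expand the functions on $\calC\setminus S$ at $(0,0)$ as power series in $v$, and substitute
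\begin{equation*}
v=\delta^{-q}\ep x\in\ep x^{-1}k[[1/x]].
\end{equation*}
This gives a homomorphism $\calO(\calC\setminus S)\otimes_kF_1\to k[[\ep]]((1/x))$ that sends $t$ to $\ep x$.

The image of $F_1$ is killed by $d/dx$. So the flat connection and its horizontal point pull back to a point $w\in W(\Lambda)$. All differentials on $V$ pull back to zero modulo $\ep$, so the connection of $w$ reduces to $\nabla_0$. Theorem \ref{thm:patch} proves the first assertion. The second follows from Lemma \ref{lem:dense}.
\end{proof}

\subsection{Finite local embedding problems}

Let $N$ be a minimal normal subgroup of a finite group scheme $G$, contained in $G^0$. It has height one, because its Frobenius kernel is normal in $G$. If $N$ is abelian, then the image of the $p$-map of $\fn$ is $G$-stable. So either the $p$-map is zero or $\fn$ is a torus.

\begin{lem}\label{lem:abelian}
Let $N$ be abelian as above, and let $P$ be a saturated torsor under $Q=G/N$. Then $P$ has a lift, and every non-saturated lift is induced from $P$ by a section $Q\to G$. If the $p$-map of $\fn$ is zero, then $P$ has a saturated lift. If $\fn$ is a torus, then the lifts form a torsor under the kernel of $1-\bC$ on $\Omega\otimes\calN$.
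\end{lem}

\begin{proof}
Lemma \ref{lem:torus}(2), with $\ft=0$ or $\ft=\calN$, gives a lift. Let $H$ be the image of $\pi^N(U)$ under a lift. Then $HN=G$, so $H\cap N$ is normal in $G$. Thus $H=G$, or $H$ maps isomorphically onto $Q$. The last assertion follows from (\ref{eq:psi}).

Suppose that the $p$-map is zero and that a section exists. By (\ref{eq:psi}), the lifts form a torsor under the infinite-dimensional $k$-space $\nabla(\calN)$. The sections form a torsor under the finite-dimensional space of cocycles $Q\to N$. The map between these two spaces is additive and commutes with the scalar action of $k$ on $N\simeq\alpha_p^{\oplus m}$. So it is not surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The condition in (2) is necessary by (\ref{eq:mu}), and it passes to quotients of $G$. We argue by induction on the order of the kernel $N$ of $G\to Q$. In (1) we may replace $Q$ by the image of $\pi^N(U)$ and $G$ by its preimage. So in both parts we may assume that $P$ is saturated and that $N$ is a minimal normal subgroup.

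Theorem \ref{thm:sa} and Lemma \ref{lem:abelian} now give (1). They also give (2), except when $\fn$ is a torus and the extension splits. In that case the connected group $G$ acts trivially on the diagonalizable group $N$. So $G=\mu_p\times Q$, and
\begin{equation*}
\dim_{\F_p}\Hom(Q,\mu_p)<\dim_{\F_p}\Hom(G,\mu_p)\le\gamma+n-1.
\end{equation*}
By (\ref{eq:mu}), some homomorphism $\pi^N(U)\to\mu_p$ does not factor through $Q$. Together with the given surjection onto $Q$, it defines a surjection onto $G$.
\end{proof}

\subsection{All finite quotients for the affine line}

Now let $U=\A^1_k$. Here we may also pull torsors back by polynomials. By Section \ref{sec:sat}, a separable polynomial preserves saturation if it keeps the \'etale part of the torsor connected. We identify a polynomial self-map of $U'$ with the one it induces on $U$.

\begin{lem}\label{lem:trace}
Let $\ft$ be a torus on $\A^1_k$, defined over $\overline{\F}_p$, whose toral sections form a nontrivial irreducible $\F_p$-local system. There are polynomials $f\in\overline{\F}_p[x]$ of arbitrarily large prime degree such that some $\bC$-fixed element of $\Omega\otimes f^*\ft$ is not the pullback of one of $\Omega\otimes\ft$.
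\end{lem}

\begin{proof}
We use the trace formula modulo $p$ in its elementary form (cf.~\cite{an00}). Descend the monodromy cover of $\ft$ to a geometrically connected Galois cover over $\F_q$, where $q=p^m$ is large. Choose a basis $e_i$ of $\ft$ over $\F_q[x]$, and write $e_i=\sum_jB_{ji}e_j^{[p]^m}$. Then
\begin{equation*}
\bC^m(\theta\otimes e_i)=\sum_jC^m(B_{ji}\theta)\otimes e_j.
\end{equation*}
This $\F_q$-linear operator lowers all large degrees. Its trace, computed in the basis $x^rdx\otimes e_i$, is the sum of the coefficients of $x^{(q-1)r}$ in ${\rm Tr}\,B$ for $r\ge1$. That sum equals $-\sum_{a\in\F_q}{\rm Tr}\,B(a)$. It is also the trace on the part where $\bC$ is bijective, and over $k$ that part is spanned by the fixed elements.

Suppose that the lemma fails. Then, for $f\in\F_q[x]$ of large prime degree, $f^*$ is an isomorphism on these parts. So $\sum_a{\rm Tr}\,B(f(a))$ does not depend on $f$. Such polynomials induce all self-maps of $\F_q$, so ${\rm Tr}\,B$ is constant on $\F_q$.

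Now ${\rm Tr}\,B(a)$ is the trace of a Frobenius element at $a$ on the local system. By the Chebotarev theorem, the character of the monodromy representation is constant. But it is a sum of distinct nontrivial absolutely irreducible characters. This contradicts the linear independence of characters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
A nontrivial finite linearly reductive group scheme has a quotient that is either $\mu_p$ or a nontrivial group of order prime to $p$. Neither occurs over $\A^1_k$. This proves necessity.

Conversely, let $G$ have no nontrivial linearly reductive quotient. By induction on the order of $G^0$, we construct a saturated $G$-torsor whose \'etale part is defined over $\overline{\F}_p$. For $G^0=1$ this is Raynaud's theorem \cite{ra94}. Otherwise let $N\subset G^0$ be a minimal normal subgroup of $G$, and let $P$ be such a torsor under $Q=G/N$.

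Suppose first that $N$ is abelian. By Lemma \ref{lem:abelian}, we may assume that $\fn$ is a torus and that the extension splits. The toral elements of $\fn$ form an irreducible module for $G/G^0$. This module is nontrivial, since otherwise $G=\mu_p\times Q$. Apply Lemma \ref{lem:trace} to $\calN$, with $\deg f$ larger than $p$ and than the order of $G/G^0$. Then $f^*P$ is saturated, and it has a lift that is not the pullback of a lift of $P$. That lift is not induced by a section, so it is saturated.

Suppose now that $N$ is non-abelian. Let $t$ be the coordinate of $U'$. For a general section $u$ of $\calN$ over $k((1/t))$, the elements $u^{[p]^i}$ with $i\ge\ell$ span a torus of rank $s>0$. By Lemma \ref{lem:torus}(2), its toral sections are horizontal for some flat connection. The wild inertia group is a pro-$p$ group, so it fixes a nonzero toral section $h$. Thus $h$ is defined over $k((t^{-1/m}))$ for some $m$ prime to $p$.

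We pull back by $t\mapsto t^m$. The \'etale part stays connected, because $G/G^0$ has no nontrivial quotient of order prime to $p$. So we may assume that $m=1$.

Let $D$ be the union of the $G(k)$-translates of the component of $Z_1$ determined by $h$. Since $h$ is not central, it has a weight $\alpha\ne0$. Consider the total space of $\fn_\alpha$ over $D$. Choose a dense affine open subset $E$ of it, stable under $G$ and under scaling, on which the elements $z^{[p]^i}$ with $i\ge\ell$ span a subbundle $\ft$. Example \ref{ex:root} gives a deformation datum on $E$. The twist of the total space is smooth and has the point $(h,0)$ over the local field, so the twist of $E$ has a point as well.

Take $\calU=\Spec k[\ep,x]$, with $\varphi$ given by $t=x^p+\ep x$. The local connection and its horizontal point pull back along $k((1/t))\to k[[\ep]]((1/x))$ to a point $w$ as in Theorem \ref{thm:patch}. Let $\hat\sigma$ be the pullback of a locally saturated formal lift at $t=0$, with $J$ large enough for the openness in Lemma \ref{lem:dense}.

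For almost all $c\in\overline{\F}_p$, Theorem \ref{thm:patch} gives a lift of the pullback of $P$ by $x^p+cx$ that is locally saturated at $0$. Only finitely many of these cyclic covers of degree $p$ are dominated by the \'etale part of $P$. So the \'etale part stays connected for almost all $c$, and the lift is saturated by Lemma \ref{lem:sat}.
\end{proof}

\end{document}
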